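\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\QI}{\operatorname{QI}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Out}{\operatorname{Out}}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathcal F}
\newcommand{\I}{\mathcal I}
\newcommand{\sT}{\mathsf T}
\newcommand{\sD}{\mathsf D}
\newcommand{\sE}{\mathsf E}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title[Rigidity of $2$--dimensional Artin groups]{Quasi-isometric rigidity of $2$--dimensional Artin groups with finite outer automorphism group}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{20F65, 20F36, 20F67, 20F69}
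\keywords{quasi-isometric rigidity, two-dimensional Artin group, Deligne complex, intersection graph}

\begin{abstract}
We classify up to quasi-isometry the two-dimensional Artin groups with at least three generators and finite outer automorphism group. The labeled defining graph is a complete invariant, with one exception: the affine groups of types $\widetilde A_2$ and $\widetilde C_2$ are commensurable. This answers a question of Huang and Osajda. Apart from this exception, every quasi-isometry is uniformly close to an isomorphism of Deligne complexes.

We also determine, from the defining graph, which two-dimensional Artin groups have finite outer automorphism group and which are strongly rigid. For groups of large type we prove the conjectures of Huang, Osajda and Vaskou on quasi-isometries and on automorphisms of the intersection graph.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
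\tableofcontents

\section{Introduction}

\subsection*{Overview}
The \emph{Artin group} $A_\Gamma$ of a finite simple graph $\Gamma$, with edges labeled by integers $\ge 2$, is generated by the vertices of $\Gamma$. Each edge $ab$ with label $m$ imposes the relation $aba\cdots=bab\cdots$, with $m$ letters on either side. We call $\Gamma$ and $A_\Gamma$ \emph{two-dimensional} if the labels of every triangle satisfy $\frac1p+\frac1q+\frac1r\le 1$, and of \emph{large type} if all labels are $\ge3$.

Huang and Osajda \cite{HO} described the quasiflats in two-dimensional Artin groups. They deduced that quasi-isometries act on the \emph{intersection graph} $\I_\Gamma$, which plays the role of a curve graph, and obtained rigidity theorems for triangle-free graphs of large type. They asked whether quasi-isometric two-dimensional Artin groups with finite outer automorphism groups must be isomorphic \cite[Question 12.1]{HO}. We answer this question and extend their rigidity theorems to all two-dimensional Artin groups.

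\subsection*{Background}
Call $\Gamma$ \emph{twistless} if it is connected and cannot be disconnected by deleting one vertex, or the two ends of one edge. The closest earlier results give the quasi-isometric classification in the following classes.
\begin{enumerate}
\item Right-angled Artin groups with finite outer automorphism group, by Huang \cite{Hu}, after Bestvina, Kleiner and Sageev \cite{BKS}.
\item Twistless triangle-free graphs of large type \cite{HO}, building on the work of Crisp \cite{Cr}.
\item Large-type graphs with a twistless hierarchy terminating in twistless stars, and twistless graphs with all labels $\ge 6$, by Huang, Osajda and Vaskou \cite{HOV}. The second case relies on Blufstein, Martin and Vaskou \cite{BMV}.
\end{enumerate}
It is conjectured in \cite[Conjectures 1.3 and 1.10]{HOV} that rigidity holds for all twistless graphs of large type. For these graphs even the finiteness of $\Out(A_\Gamma)$ has remained open; see \cite[Section 2.6]{Jo}. None of the classes above contains a graph in which the label $2$ occurs together with larger labels.

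\subsection*{Quasi-isometric classification}
For a set $U$ of vertices, let $U^\perp$ be the set of vertices joined to every element of $U$ by an edge labeled $2$. An edge is \emph{large} if its label is $\ge3$. A vertex is \emph{right-angled} if it lies on no large edge.

\begin{definition}
A two-dimensional graph $\Gamma$ is \emph{stiff} if
\begin{itemize}
\item[(S1)] $\Gamma$ is twistless and has at least three vertices;
\item[(S2)] $\Gamma\setminus(\{a\}\cup a^\perp)$ is connected for every vertex $a$;
\item[(S3)] $(u^\perp)^\perp=\{u\}$ for every right-angled vertex $u$.
\end{itemize}
\end{definition}

In large type, (S2) and (S3) follow from (S1). Let $\Delta_{pqr}$ be the triangle with labels $p,q,r$. The triangles $\Delta_{333}$, $\Delta_{244}$, $\Delta_{236}$ are \emph{Euclidean}, and we call the first two \emph{exceptional}. By Charney and Crisp \cite{CC}, both exceptional groups have finite outer automorphism group and embed with finite index in the mapping class group of the five-punctured sphere. Their abelianizations differ, so the question above has a negative answer for this pair. We show that there is no other such pair.

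We identify $A_\Gamma$ with the set of rank $0$ vertices of its Deligne complex $D_\Gamma$. Isomorphisms of Deligne complexes are required to preserve the ranks of vertices.

\begin{theorem}\label{thm:main}
Let $\Gamma,\Gamma'$ be stiff, with $\Gamma$ not exceptional, and let $q\colon A_\Gamma\to A_{\Gamma'}$ be a $(\lambda,\kappa)$--quasi-isometry. There is a unique isomorphism $f\colon D_\Gamma\to D_{\Gamma'}$ whose restriction to $A_\Gamma$ is at finite distance from $q$. This distance is bounded in terms of $\lambda,\kappa,\Gamma,\Gamma'$. In particular, $\Gamma$ and $\Gamma'$ are isomorphic as labeled graphs.
\end{theorem}

Let $N_\Gamma$ be the finite group of automorphisms of $A_\Gamma$ that permute the generators and their inverses.

\begin{theorem}\label{thm:class}
Let $\Gamma,\Gamma'$ be two-dimensional, with at least three vertices.
\begin{enumerate}
\item $\Out(A_\Gamma)$ is finite if and only if $\Gamma$ is stiff. If $\Gamma$ is stiff and not exceptional, then $\Aut(A_\Gamma)=A_\Gamma\rtimes N_\Gamma$.
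\item Suppose $\Out(A_\Gamma)$ and $\Out(A_{\Gamma'})$ are finite. Then $A_\Gamma$ and $A_{\Gamma'}$ are quasi-isometric if and only if $\Gamma\cong\Gamma'$ as labeled graphs or both graphs are exceptional.
\end{enumerate}
\end{theorem}

\subsection*{Rigidity}
Let $X_\Gamma$ be the universal cover of the presentation complex of $A_\Gamma$, and $\Aut(X_\Gamma)$ its group of cellular automorphisms.

\begin{theorem}\label{thm:qi}
Let $\Gamma$ be stiff, not exceptional, and without right-angled vertices.
\begin{enumerate}
\item Every self quasi-isometry of $A_\Gamma$ is uniformly close to a unique element of $\Aut(X_\Gamma)$. Hence $\QI(A_\Gamma)\cong\Aut(X_\Gamma)$, and every finitely generated group quasi-isometric to $A_\Gamma$ acts properly and cocompactly on $X_\Gamma$.
\item If $\Gamma'$ is any two-dimensional graph and $A_{\Gamma'}$ is quasi-isometric to $A_\Gamma$, then $\Gamma'\cong\Gamma$.
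\end{enumerate}
\end{theorem}

Following \cite{HO}, a group is \emph{strongly rigid} if each of its self quasi-isometries is at finite distance from an automorphism. We call $\Gamma$ \emph{star rigid} if no non-trivial element of $N_\Gamma$ fixes a vertex together with all its neighbors. For connected graphs of large type this is the notion used in \cite{HOV}.

\begin{theorem}\label{thm:strong}
Let $\Gamma$ be two-dimensional, with at least three vertices. Then $A_\Gamma$ is strongly rigid if and only if $\Gamma$ is stiff, star rigid and not exceptional. In that case every finitely generated group quasi-isometric to $A_\Gamma$ has a finite index subgroup that maps to $A_\Gamma$ with finite kernel and finite index image.
\end{theorem}

In large type we need only an automorphism of the intersection graph, rather than a quasi-isometry.

\begin{theorem}\label{thm:ivanov}
Let $\Gamma\ne\Delta_{333}$ be a twistless graph of large type with at least three vertices. Then $\Aut(X_\Gamma)\to\Aut(\I_\Gamma)$ is an isomorphism of topological groups. Thus $\Aut(\I_\Gamma)$ is locally compact. If $\Gamma$ is star rigid, it is discrete and contains $A_\Gamma$ with finite index.
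\end{theorem}

Theorems \ref{thm:qi}--\ref{thm:ivanov} contain the open implications of \cite[Conjectures 1.3 and 1.10]{HOV}; the converse implications are proved there. The remaining graph $\Delta_{333}$ belongs to the theory of mapping class groups.

\subsection*{Comments on the proof}
We start from the invariance of $\I_\Gamma$ proved in \cite{HO}, and work with the incidence graph $J$ of standard trees and rank $2$ vertices in $D_\Gamma$.

\medskip\noindent\emph{Step 1.} A quasi-isometry preserves the linear relations between flats. These relations detect the types of the vertices of $\I_\Gamma$, so we obtain an isomorphism $J\to J'$.

\medskip\noindent\emph{Step 2.} The cycle space of $J$ is a direct sum indexed by the chambers of $D_\Gamma$. An isomorphism $J\to J'$ thus gives two decompositions of one vector space. We show that they have a common refinement modulo right-angled squares. This is the main new idea. It replaces the analysis of individual cycles of standard trees used in \cite{Cr,BMV,HOV}. Such cycles can leave a chamber when the label $2$ is present, as an example in \cite{BMV} shows.

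\medskip\noindent\emph{Step 3.} Given the common refinement, a parity count shows that a chamber can only be pulled apart along a subgraph forbidden by (S1)--(S3).

\medskip
Several tools are borrowed. Gauss--Bonnet arguments for cycles of standard trees appear in \cite{Va,BMV}, and arrows between adjacent chambers in \cite{Va}. Separation by stars is the key to \cite{Hu}. Short cycles are used to distinguish vertices of $\I_\Gamma$ in \cite{HOV}. Our description of flats is close to those in \cite{HO,MP}.

\subsection*{On the structure of the paper}
Section~\ref{s:prelim} collects background. Section~\ref{s:polygons} studies disc diagrams. Steps 2 and 3 are carried out in Section~\ref{s:incidence}, and Step 1 in Section~\ref{s:types}. Section~\ref{s:app} contains the proofs of Theorems \ref{thm:main}--\ref{thm:ivanov}.

\section{The Deligne complex and the intersection graph}\label{s:prelim}

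From now on all defining graphs are two-dimensional and all chains have coefficients in $\Z/2$. We drop the subscript $\Gamma$, and use primes for objects attached to $\Gamma'$. By \cite{vdL}, the group $A_\Lambda$ of a full subgraph embeds in $A$, and $A_{\Lambda_1}\cap A_{\Lambda_2}=A_{\Lambda_1\cap\Lambda_2}$. The complex $X$ is contractible \cite{CD}. A \emph{block} of $X$ is the subcomplex spanned by a coset $gA_e$, where $e$ is an edge of $\Gamma$.

\subsection{Standard trees}
The \emph{Deligne complex} $D$ realizes the poset of cosets $\{g\}$, $g\langle a\rangle$ and $gA_e$. These are its vertices of \emph{rank} $0$, $1$ and $2$. We write $y_a=\langle a\rangle$ and $v_e=A_e$. The \emph{label} $m(v)$ of $v=gA_e$ is the label of $e$, and $v$ is \emph{large} if $m(v)\ge 3$. Let $Y$ be the graph spanned by the vertices of ranks $1$ and $2$. The \emph{chamber} $g$ is the closed star of $\{g\}$. It is the cone over a subdivided copy $\Gamma_g\subset Y$ of $\Gamma$.

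Give each simplex the Euclidean metric with angle $\pi/2$ at its rank $1$ vertex, angle $\pi/(2m(v))$ at its rank $2$ vertex $v$, and with the side opposite $v$ of length $1$. Then $D$ is CAT(0) \cite{CD}. The link of a rank $0$ vertex is $\Gamma$, where an edge labeled $m$ has length $\pi-\pi/m$.

A \emph{standard tree} is the fixed set of a conjugate $t$ of a generator. We call $t$ its \emph{generator}, and write $T_a$ for the tree of $a$. By \cite[Lemma 8]{Cr}, a standard tree is a convex subtree of $Y$ and is the fixed set of every non-trivial power of $t$. Any other non-trivial elliptic element fixes just one point, a rank $2$ vertex. Each edge and each rank $1$ vertex of $Y$ lies in exactly one standard tree. Hence two standard trees share at most one point, which has rank $2$. Also, $v_e\in T_a$ if and only if $a\in e$.

\subsection{Links of rank $2$ vertices}\label{ss:links}
Let $v$ have label $m$. Its link $L_v$ has a vertex for each rank $1$ neighbor of $v$, and an edge of length $\pi/m$ for each chamber containing $v$. An immersed path in $L_v$ is a sequence of chambers with $g_i=g_{i-1}s_i^{k_i}$, where $s_i$ alternates between two generators. The non-zero integers $k_i$ are its \emph{exponents}.

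If $m=2$, then $L_v$ is complete bipartite and exactly two standard trees pass through $v$. We call them \emph{perpendicular}.

Let $m\ge3$. Let $\F_v$ be the graph of standard trees through $v$, where two trees are adjacent if they contain the two ends of an edge of $L_v$. Modulo its center, the stabilizer of $v$ is the Hecke group $\Z/2*\Z/m$ for odd $m$, and has index two in it for even $m$. The two generators act as parabolics fixing the ends of an edge in the tiling of $\mathbb H^2$ by ideal $m$--gons. This gives the following classical description.
\begin{itemize}
\item $\F_v$ is the $1$--skeleton of this tiling. The stabilizer of $v$ modulo its center acts faithfully on it. The action is transitive on edges, and on oriented edges if $m$ is odd. The generator of a tree $T$ moves each edge at $T$ to the next one.
\item $L_v\to\F_v$ is a covering. Its deck group is generated by right multiplication by the Garside element $\delta=aba\cdots$. The boundary of an $m$--gon lifts to a path with all exponents $1$ or all exponents $-1$, whose ends differ by $\delta$ or $\delta^{-1}$ respectively.
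\end{itemize}
The next lemma is well known; compare \cite{AS}, \cite[Lemma 39]{Cr} and \cite{MP}.

\begin{lemma}\label{lem:link}
Consider a non-trivial immersed path in $L_v$.
\begin{enumerate}
\item If its ends lie in the same standard tree, it has at least $m$ edges. If it has exactly $m$, its exponents have a common sign, which is determined by the ordered pair of ends. For $m\ge3$ they then equal $\pm1$.
\item If it is an immersed closed path, it has at least $2m$ edges. If it has exactly $2m$, then opposite exponents add up to zero, and the sign changes exactly twice around the path.
\end{enumerate}
\end{lemma}

\begin{proof}
This is clear for $m=2$. For $m\ge3$, project to $\F_v$, whose shortest cycles are the $m$--gons. This gives (1). In (2), the winding numbers of the projection around the $m$--gons add up to zero. Split the projection into embedded cycles and backtracks. There is at least one embedded cycle, and each has non-zero total winding number, so there are at least two. If the length is $2m$, they are two oppositely oriented $m$--gons. The exponents are then $(k,1,\dots,1,k',-1,\dots,-1)$, and $k'=-k$ because their sum is zero.
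\end{proof}

\subsection{The incidence graph}
Let $J$ be the bipartite graph whose vertices are the standard trees and the rank $2$ vertices, with edges given by incidence. Sending each rank $1$ vertex to its tree defines a homotopy equivalence $Y\to J$ that embeds each $\Gamma_g$. For a cycle $\xi$ of $J$, write $|\xi|$ for the corresponding cycle of $Y$. The contractible complex $D$ is obtained from $Y$ by coning off the graphs $\Gamma_g$. So the cycle space of $J$ is
\begin{equation}\label{eq:sum}
V=\bigoplus_{g\in A}V_g,\qquad V_g=H_1(\Gamma_g).
\end{equation}

\subsection{The intersection graph}
The vertices of $\I$ are the parallelism classes of single-labeled plain lines, diamond lines and Coxeter lines in $X$ \cite[Definition 10.13]{HO}. As in \cite{HOV}, we say that they have \emph{type} $\sT$, $\sD$ and $\sE$. The lines in a class $x$ are stabilized by a common cyclic group $Z_x$ \cite[Lemma 10.15]{HO}. Two classes are adjacent if, after passing to finite index subgroups, $Z_x$ and $Z_y$ generate $\Z^2$. We denote such a group by $Z_{xy}$.

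Vertices of type $\sT$ correspond to standard trees, and $Z_x$ is generated by a power of the generator of the tree. Vertices of type $\sD$ correspond to large rank $2$ vertices, and $Z_x$ is central in the stabilizer. For type $\sE$, the group $Z_x$ acts hyperbolically on $D$; we recall Coxeter lines in Section~\ref{s:types}. Commuting elliptic elements have a common fixed point. It follows that two trees are adjacent exactly when they are perpendicular, and that the neighbors of a large vertex are the trees through it. So $J$ is obtained from the full subgraph of $\I$ on the vertices of types $\sT$ and $\sD$ by subdividing the edges between trees.

\begin{theorem}[{\cite[Theorem 10.16 and its proof]{HO}}]\label{thm:HO}
Suppose $\Gamma$ and $\Gamma'$ are connected, have no vertex of valence one, and satisfy \textup{(S3)}. A quasi-isometry $q\colon A\to A'$ induces an isomorphism $\phi\colon\I\to\I'$. For every edge $xy$, the set $q(Z_{xy})$ is at finite Hausdorff distance from $Z_{\phi(x)\phi(y)}$.
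\end{theorem}

\section{Polygons of standard trees}\label{s:polygons}

In this section we assign an area to cycles of $J$, in a way that is respected by a given isomorphism $J\to J'$.

\subsection{Area and disc diagrams}
A \emph{polygon} is an embedded cycle of $J$. Its trees are its \emph{sides} and its rank $2$ vertices are its \emph{corners}. It has at least three corners. It is \emph{basic} if it lies in some $\Gamma_g$. A \emph{square} is a basic polygon with four corners, all labeled $2$. Squares are induced cycles of $\Gamma$, since no triangle has two labels $2$.

An \emph{angle function} is an integer function $\mu$ on rank $2$ vertices such that $\mu=2$ where $m=2$, $3\le\mu\le m$ elsewhere, and $\sum1/\mu\le1$ over the corners of every basic triangle. For example, $\mu=m$ is an angle function. The \emph{area} of a polygon $\gamma$ is
\[
\alpha(\gamma)=\sum_{v\text{ corner}}\Big(\pi-\frac{\pi}{\mu(v)}\Big)-2\pi .
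\]
We use the same formula for closed immersed paths in $\Gamma_g$, counting corners with multiplicity. For these $\alpha\ge0$, and equality is possible only for squares and triangles.

Suppose two non-consecutive sides of $\gamma$ meet. Cutting $\gamma$ at their common vertex gives polygons with fewer corners such that
\begin{equation}\label{eq:chord}
\gamma=\gamma_1+\gamma_2,\qquad \alpha(\gamma_1)+\alpha(\gamma_2)<\alpha(\gamma).
\end{equation}
Otherwise we call $\gamma$ \emph{chordless}. A chordless basic polygon is an induced cycle of $\Gamma$.

If $\gamma$ is chordless, then $|\gamma|$ is an embedded loop. It therefore bounds a reduced disc diagram $M\to D$, where $M$ is a disc and links of vertices are mapped by immersions. The rank $0$ vertices of $M$ are interior, and we call their stars \emph{tiles}. The boundary of a tile $\tau$ is a closed immersed path in some $\Gamma_g$, also denoted $\tau$. The cycle $\gamma$ is the sum of the tiles.

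Assign angles to the simplices of $M$ as in $D$, with $\mu$ in place of $m$. By Lemma~\ref{lem:link}, the total angle is at least $2\pi$ at interior vertices of ranks $1$ and $2$, and at least $\pi$ at boundary vertices other than corners. At a corner $v$ it is at least $\pi/\mu(v)$. Let $\varepsilon(M)\ge0$ be the total amount by which these bounds are exceeded. The Gauss--Bonnet formula reads
\begin{equation}\label{eq:GB}
\sum_\tau\alpha(\tau)+\varepsilon(M)=\alpha(\gamma).
\end{equation}
By \eqref{eq:chord}, \eqref{eq:GB} and induction, every polygon has non-negative area.

The excess at a rank $1$ vertex is a multiple of $\pi$. If it always vanishes, then $M$ consists of polygonal tiles glued along sides. Two tiles with a common side lie in chambers $g$ and $ga^k$ with $k>0$, and we draw an \emph{arrow} across the side from the first to the second. A tile that meets a triangle $abc$ along the side $a$ contains the path $b,a,c$. Hence:
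\begin{equation}\label{eq:nbr}
\text{an induced tile next to a triangle is the same triangle of }\Gamma.
\end{equation}

\begin{lemma}\label{lem:arrows}
If $\varepsilon(M)=0$ and all tiles are triangles, then $M$ has only one tile.
\end{lemma}

\begin{proof}
Suppose $M$ has $t>1$ tiles, $i$ interior rank $2$ vertices and $s$ boundary sides, and $\gamma$ has $n$ corners. Euler's formula gives $t=2i+s-2$. Each corner of $\gamma$ lies in a single tile, and these $n$ tiles are exactly the ones with two boundary sides. So the number of tiles with no boundary side is
\[
t-(s-n)=2i+n-2>2i.
\]
Call a corner of a tile \emph{extremal} if both sides at it are interior and their arrows both enter or both leave the tile. A triangle with three interior sides has an extremal corner. By Lemma~\ref{lem:link}, there are exactly two extremal corners at each interior vertex and none at boundary vertices. This is a contradiction.
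\end{proof}

\begin{lemma}\label{lem:equality}
Suppose some tile $\tau$ is an induced cycle of $\Gamma$ with $\alpha(\tau)=\alpha(\gamma)$. Then either $\tau$ is the only tile, or no tile is a triangle. In both cases all other tiles are squares.
\end{lemma}

\begin{proof}
By \eqref{eq:GB}, $\varepsilon(M)=0$ and the other tiles are squares or triangles. So all tiles are induced. If one is a triangle, then all are, by \eqref{eq:nbr}, and Lemma~\ref{lem:arrows} applies.
\end{proof}

\subsection{A common angle function}\label{ss:common}
Let $\phi\colon J\to J'$ be an isomorphism taking trees to trees. It preserves the label $2$, since the corresponding vertices are the rank $2$ vertices of valence two. We do not yet know that it preserves other labels.

A \emph{right triangle} is a polygon with three corners, one of which is labeled $2$. Apply \eqref{eq:GB} with $\mu=m$: the angles of a diagram at the three corners add up to at most $\pi$. So only one corner is labeled $2$, and the opposite side is the \emph{hypotenuse}. The other corners $v,w$ satisfy $1/m(v)+1/m(w)\le1/2$, and fewer than $m(v)/2$ tiles meet at $v$.

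For a large vertex $v$, let $G_v$ be the graph of trees through $v$, where two trees are adjacent if they are the sides at $v$ of a right triangle. Then $G_v\subset\F_v$ if $m(v)\le4$. If $m(v)=3$, then $G_v$ either has no edges or is the Farey graph $\F_v$.

\begin{lemma}\label{lem:three}
If $v$ is a corner of a right triangle and $m(v)=3$, then $v'=\phi(v)$ has label $3$.
\end{lemma}

\begin{proof}
Let $m'$ be the label of $v'$. The graph $G_{v'}\cong G_v$ is the Farey graph. The stabilizer of $v'$ modulo its center acts faithfully on it, so embeds in $\mathrm{PGL}_2(\Z)$, where finite orders are at most $3$. It has an element of order $m'$ if $m'$ is odd, and of order $m'/2$ otherwise. Hence $m'\in\{3,4,6\}$. If $m'=4$, then $G_{v'}\subset\F_{v'}$ is bipartite, which is false.

Suppose $m'=6$. As $G_{v'}$ contains a $3$--cycle, one of its edges $\{T,S\}$ joins two vertices in the same class of the bipartite graph $\F_{v'}$. Consider any right triangle with sides $T,S$ at $v'$ and hypotenuse $T$. Let $w$ be its other large corner and $M$ a diagram for it. The number of tiles at $v'$ is even and less than $3$, so it is $2$. Thus $T$ and $S$ are joined by a path of length two in $\F_{v'}$, necessarily unique. Let $j$ be its exponent.

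\emph{Claim. The sign of $j$ is determined by the segment $[v',w]$.}

The angle at $v'$ is $\pi/3$, so the total area of the tiles is less than $\pi/6$, and there is no excess at rank $1$ vertices. Tiles other than triangles and squares have area at least $\pi/6$. By \eqref{eq:nbr}, all tiles are copies of one triangle of $\Gamma'$. Its labels are $2,6,p$ for some $p\ge3$. There are at least two tiles, each of area $\pi/3-\pi/p$, so $p=3$. The angle at $w$ is then at least $\pi/6$. Therefore $M$ is a Euclidean triangle with angles $\pi/2,\pi/3,\pi/6$ in the $(2,3,6)$ reflection tiling.

The bisector at $v'$ is a line of this tiling. Let $u$ be the point where it meets the opposite side. Reflecting that side in the bisector gives another line of the tiling, which runs from $u$ to the midpoint $o$ of the hypotenuse. By Lemma~\ref{lem:link}(2), arrows are constant along lines. By Lemma~\ref{lem:link}(1), the arrows at $o$ are determined by the hypotenuse, and all arrows at $u$ turn the same way around $u$. So the hypotenuse determines the arrow on the bisector, which is the sign of $j$. This proves the claim.

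A conjugate of the automorphism inverting all generators of $A'$ fixes $v'$ and $T$, and takes $S$ to the tree $S^*$ with exponent $-j$. So $\{T,S^*\}$ is also an edge of $G_{v'}$. Now work in $J$, where $v$ has label $3$. By transitivity on oriented edges, there is a right triangle with corner $v$, hypotenuse $\phi^{-1}(T)$ and side $\phi^{-1}(S)$. A power of the generator of $\phi^{-1}(T)$ fixes the hypotenuse pointwise and takes $\phi^{-1}(S)$ to $\phi^{-1}(S^*)$. The images under $\phi$ of these two right triangles contradict the claim.
\end{proof}

\begin{corollary}\label{cor:mu}
The function $\mu(v)=\min\{m(v),m(\phi(v))\}$ is an angle function both for $J$ and, via $\phi$, for $J'$.
\end{corollary}

\begin{proof}
Only right triangles need checking. Let $v,w$ be the large corners of one. If $\mu(v),\mu(w)\ge4$, we are done. If $\mu(v)=3$, then both labels of $v$ equal $3$, by Lemma~\ref{lem:three} for $\phi$ or $\phi^{-1}$. So both labels of $w$ are at least $6$.
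\end{proof}

\section{Rigidity of the incidence graph}\label{s:incidence}

This section is devoted to the following combinatorial theorem.

\begin{theorem}\label{thm:J}
Let $\Gamma$ be stiff and let $\phi\colon J\to J'$ be an isomorphism taking trees to trees. Then $\phi$ maps each $\Gamma_g$ into some $\Gamma'_h$. If $\Gamma'$ is stiff too, then $\phi$ is induced by a unique isomorphism $D\to D'$.
\end{theorem}

\subsection{Comparing the two decompositions}
We identify $J$ with $J'$ through $\phi$ and measure area with the function of Corollary~\ref{cor:mu}. By \eqref{eq:sum} we have two decompositions $V=\bigoplus_gV_g=\bigoplus_hV'_h$.

Let $Q\subset V$ be spanned by the squares of $J$. It is also spanned by the squares of $J'$. Indeed, a square of one graph has area $0$, so it is chordless by \eqref{eq:chord}. In a diagram for it on the other side all tiles have area $0$, and Lemma~\ref{lem:equality} shows that they are squares. Denote images in $\overline V=V/Q$ by a bar. Then $\overline V=\bigoplus_g\overline V_g=\bigoplus_h\overline V{}'_h$.

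\begin{prop}\label{prop:refine}
We have $\overline V=\bigoplus_{g,h}\big(\overline V_g\cap\overline V{}'_h\big)$.
\end{prop}

\begin{proof}
The sum is clearly direct. Let $U$ be its preimage in $V$, and suppose $U\ne V$. Polygons span $V$ and their areas form a discrete set, so there is a polygon $\gamma\notin U$ of least area. By \eqref{eq:chord}, it is chordless.

Take a diagram for $\gamma$ in $D$. Some tile $\tau$ is not in $U$, and $\alpha(\tau)\le\alpha(\gamma)$ by \eqref{eq:GB}. If $\tau$ were not embedded, or had a chord, it would be a sum of polygons of smaller area, all of which lie in $U$. So $\tau$ is an induced cycle and $\alpha(\tau)=\alpha(\gamma)$. By Lemma~\ref{lem:equality}, $\overline\gamma=\overline\tau$ lies in some $\overline V_g$. The same argument in $D'$ shows that $\overline\gamma$ lies in some $\overline V{}'_h$. Thus $\gamma\in U$, a contradiction.
\end{proof}

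It suffices to prove the first part of Theorem~\ref{thm:J} for $g=1$. Write $T'_a=\phi(T_a)$ and $v'_e=\phi(v_e)$. An embedded cycle $\gamma$ of $\Gamma=\Gamma_1$ has a realization $|\gamma|'$ in $Y'$, made of segments of the trees $T'_a$. It also has a decomposition $\gamma=\sum_h\gamma_h$ with $\gamma_h\in V'_h$.

\begin{corollary}\label{cor:large}
Suppose $\gamma_h$ passes through a large vertex $u\in D'$. Then $u=v'_{ab}$ for an edge $ab$ of $\Gamma$. The two edges of $\Gamma'_h$ at $u$ lie in $T'_a$ and $T'_b$, and both belong to $|\gamma|'$.
\end{corollary}

\begin{proof}
By Proposition~\ref{prop:refine}, $\gamma_h\in V_1+Q$. Elements of $Q$ avoid large vertices. So the two edges of $J$ that $\gamma_h$ uses at $u$ lie in $\Gamma_1$. Hence $u=v'_{ab}$ and the two trees are $T'_a,T'_b$.

This holds for every $h$ such that $\gamma_h$ passes through $u$. The corresponding edges of $L_u$ thus all cover the same edge of $\F_u$, so they are pairwise disjoint. Therefore no cancellation occurs at $u$ in the sum $|\gamma|'=\sum_h|\gamma_h|'$.
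\end{proof}

\subsection{Separation and parity}
For a standard tree $S\subset D$, let $\Lambda_S$ be the set of vertices $a\in\Gamma$ such that $T_a$ is equal or perpendicular to $S$.

\begin{lemma}\label{lem:sep}
The graph $\Gamma\setminus\Lambda_S$ is connected.
\end{lemma}

\begin{proof}
If $S=T_a$, this is (S2). If $|\Lambda_S|\le1$, it follows from (S1). Assume we are in neither case. We first find two distinct vertices in $\Lambda_S^\perp$.

Fix $b\in\Lambda_S$. Let $u_b=S\cap T_b$, and let $v_{bd}$ be the vertex following $y_b$ on the segment $[y_b,u_b]$. Take any other $c\in\Lambda_S$ and put $u_c=S\cap T_c$. The vertices $b,c$ are not adjacent, as no polygon with three corners has two labeled $2$. So the path $y_b,\{1\},y_c$ is a geodesic. The quadrilateral $y_b,u_b,u_c,y_c$ has four right angles, so it spans a flat rectangle \cite[II.2.11]{BH}. At $\{1\}$ this rectangle gives a path of length $\pi$ in $\Gamma$ from $b$ to $c$, starting with the edge $bd$. All edges have length at least $\pi/2$, so the path is $b,d,c$ and both labels are $2$. Thus $d\in\Lambda_S^\perp$.

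Since $S\ne T_d$, the segment $[y_b,u_b]$ continues past $v_{bd}$ to a vertex $d^ky_b$. The element $d^k$ preserves $T_c$ for all $c\in\Lambda_S$, so we can repeat the argument in the chamber $d^k$. We get $d^*\in\Lambda_S^\perp$, and $d^*\ne d$ because the segment does not backtrack.

Now $\Lambda_S\subset d^\perp$, and $\Gamma\setminus(\{d\}\cup d^\perp)$ is connected by (S2). Each vertex of $d^\perp$ has a neighbor in this graph, because it has valence at least two and $d^\perp$ spans no edge. Finally, $d$ has a neighbor outside $\Lambda_S$. Otherwise $d$ would be right-angled with $d^*\in(d^\perp)^\perp$, contrary to (S3).
\end{proof}

Let $S\subset D'$ be a standard tree. A \emph{sheet} along $S$ is a choice of a chamber $h_y\ni y$ for every rank $1$ vertex $y\in S$, subject to one condition. For each $u\in S$ with label $2$, the chambers $h_y$ with $y$ adjacent to $u$ share an edge $\epsilon_u\subset Y'$ at $u$ that is not in $S$. As $S$ is a tree and $L_u$ is complete bipartite, any one choice of $h_y$ extends to a sheet.

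Fix a sheet and a cycle $\gamma$ as above. For a rank $2$ vertex $u\in S$, let $n(u)\in\Z/2$ count the neighbors $y\in S$ of $u$ such that $\gamma_{h_y}$ contains the edge $yu$.

\begin{lemma}\label{lem:parity}
We have $\sum_un(u)=0$. If $u$ has label $2$, then $n(u)=1$ if and only if $\epsilon_u\subset|\gamma|'$.
\end{lemma}

\begin{proof}
Each cycle $\gamma_{h_y}$ has even valence at $y$, which gives the first statement. The chambers containing $\epsilon_u$ are exactly the $h_y$ with $y$ adjacent to $u$. Moreover, $\gamma_{h_y}$ contains $yu$ if and only if it contains $\epsilon_u$. This gives the second.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:J}}
Let $p,b,r$ be an embedded path in $\Gamma$. By (S1), it extends to an embedded cycle.

\medskip\noindent\emph{Step 1. The segment $[v'_{pb},v'_{br}]\subset T'_b$ has no rank $2$ vertex in its interior.}

Suppose $u$ is such a vertex, and first let $u$ be large. For any embedded cycle $\gamma$ through $p,b,r$, some $\gamma_h$ passes through $u$. By Corollary~\ref{cor:large}, $u=v'_{bd}$ for a neighbor $d\ne p,r$ of $b$, and $\gamma$ passes through $d$. So the edge $bd$ separates $p$ from $r$, contrary to (S1).

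Now let $u$ have label $2$. Let $S$ be the other tree through $u$, and $\Lambda=\Lambda_{\phi^{-1}(S)}$. Then $b\in\Lambda$. We have $p,r\notin\Lambda$, because $u\neq v'_{pb},v'_{br}$ and no polygon with three corners has two labeled $2$. By Lemma~\ref{lem:sep}, there is an embedded cycle $\gamma$ through $p,b,r$ that meets $\Lambda$ only in $b$. Choose a sheet along $S$ with $\epsilon_u\subset|\gamma|'$, so that $n(u)=1$. No side of $\gamma$ other than $T'_b$ is perpendicular to $S$, so $n$ vanishes at all other vertices labeled $2$. Since $S$ is not a side of $\gamma$, Corollary~\ref{cor:large} shows that $n$ vanishes at large vertices. This contradicts Lemma~\ref{lem:parity}.

\medskip
By Step 1, the vertices $v'_e$ with $e\ni b$ are pairwise at combinatorial distance two in the tree $T'_b$. So they have a unique common neighbor $y'_b$. The maps $y_b\mapsto y'_b$ and $v_e\mapsto v'_e$ embed $\Gamma_1$ in $Y'$, and $|\gamma|'$ is the image of $\gamma$.

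\medskip\noindent\emph{Step 2. The image of $\Gamma_1$ lies in one chamber.}

For each edge $e=pb$ there is a unique chamber $h(e)$ containing $y'_p,v'_e,y'_b$. This is clear for the label $2$. For a large edge it follows from Corollary~\ref{cor:large}, applied to a cycle through $e$.

We show that $h(pb)=h(br)$. Take an embedded cycle $\gamma$ through $p,b,r$, and a sheet along $T'_b$ whose chamber at $y'_b$ is $h(pb)$. The only rank $2$ vertices of $|\gamma|'$ on $T'_b$ are $v'_{pb}$ and $v'_{br}$. By Corollary~\ref{cor:large} and Lemma~\ref{lem:parity}, $n$ vanishes at all others and $n(v'_{pb})=1$. So $n(v'_{br})=1$. By the same two results, the edges of $\Gamma'_{h(pb)}$ at $v'_{br}$ lie in $|\gamma|'$. Thus $h(pb)=h(br)$. As $\Gamma$ is connected, $h(e)$ does not depend on $e$.

\medskip
Finally, let $\Gamma'$ be stiff too. By (S1), the subgroups $A_e$ have trivial intersection, so a chamber is determined by its rank $2$ vertices. Applying the above to $\phi$ and $\phi^{-1}$, we get a bijection between chambers. Step 1 gives a bijection between rank $1$ vertices, each being determined by its rank $2$ neighbors. These bijections respect incidence, and define the required isomorphism.\qed

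\section{Quasi-isometries preserve the types of vertices}\label{s:types}

Here we show that the isomorphism of Theorem~\ref{thm:HO} preserves types, unless $\Gamma$ is exceptional. Throughout this section $\Gamma$ and $\Gamma'$ are stiff.

\subsection{Flats}
By a \emph{flat} we mean a subcomplex of $X$ that is homeomorphic to a plane, quasi-isometrically embedded, and cocompact under a subgroup $\Z^2\le A$. We regard a flat as an infinite $2$--cycle.

\begin{lemma}\label{lem:cycles}
A $(\lambda,\kappa)$--quasi-isometry $q\colon A\to A'$ induces an isomorphism $q_*$ between the groups of possibly infinite cellular $2$--cycles of $X$ and $X'$, which commutes with locally finite sums. If $F,F'$ are flats and $q(F)$ is at finite Hausdorff distance from $F'$, then $q_*F=F'$, and the distance is bounded in terms of $\lambda,\kappa,\Gamma,\Gamma'$.
\end{lemma}

\begin{proof}
Both complexes are contractible and cocompact. So $q$ is uniformly close to a cellular map under which cells have uniformly bounded images, and any two such maps at finite distance are properly homotopic. There are no $3$--cells, so $2$--cycles are the same as locally finite homology classes. This defines $q_*$, and a quasi-inverse of $q$ induces its inverse.

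The restriction $q|_F$ is at finite distance from a proper homotopy equivalence $F\to F'$, so $q_*F=F'$. The support of $q_*F$ lies in a uniform neighborhood of $q(F)$. Applying this also to the quasi-inverse gives the bound.
\end{proof}

In particular, two flats at finite Hausdorff distance are equal. We now attach to every edge $xy$ of $\I$ a flat $F_{xy}$ at finite Hausdorff distance from $Z_{xy}$. We use the flats of \cite[Section 5.2]{HO}.

If two trees meet at a vertex labeled $2$, their flat is the corresponding block. If $v$ is large, the diamond lines in its block are the chains of $2$--cells with tips in a coset $g\langle\delta\rangle$. They correspond to the edges of $\F_v$, and each $2$--cell of the block lies in exactly one. The flat $F_{Tv}$ is the union of the diamond lines given by the edges at $T$. We call flats of these two kinds \emph{block flats}.

Let $P\subset\Gamma$ be a Euclidean triangle. Consider the reflection tiling of the plane by copies of $P$, and its dual complex. Choose a Weyl chamber at infinity $\eta$, and orient every dual edge towards $\eta$. Once the image of one vertex is chosen, the dual complex has a unique map to $X$ preserving labels and orientations. Its image is a \emph{Coxeter flat}. The cells crossed by a line of the tiling parallel to a boundary ray of $\eta$ form a \emph{Coxeter line}. That line of the tiling maps to a geodesic in a standard tree $T$, the \emph{wall} of the Coxeter line. The translates of the Coxeter line under the generator of $T$ form a \emph{Coxeter-plain flat}. They are all the Coxeter lines with this wall.

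Each side of a Coxeter line is a sequence of chambers along the wall with all exponents $1$. This defines the \emph{positive direction} of the wall. Conversely, every such sequence of chambers along a line of the tiling bounds a Coxeter line. A Coxeter line belongs, as such, to exactly one Coxeter flat and one Coxeter-plain flat.

\begin{lemma}\label{lem:strip}
Let $\ell$ be the wall of a Coxeter line $L$ of type $P$. Let $\Sigma\subset D$ be a Euclidean half-plane bounded by $\ell$, or a Euclidean strip bounded by $\ell$ and another line in $Y$. Then $\Sigma$ is tiled by copies of $P$. Each line of the tiling transverse to $\ell$ has exponent $1$ when crossed in the positive direction of $\ell$. Each line of the tiling parallel to $\ell$ is the wall of a Coxeter line parallel to $L$.
\end{lemma}

\begin{proof}
Since $D$ is two-dimensional, $\Sigma$ is a subcomplex. It is a union of tiles of area $0$ for $\mu=m$, and these are induced cycles. A tile along $\ell$ contains two edges of $P$, so it is $P$. By \eqref{eq:nbr}, so are all tiles.

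Exponents are constant along lines by Lemma~\ref{lem:link}(2). A transverse line ends on $\ell$, where its exponent is $1$ by Lemma~\ref{lem:link}(1) and the definition of $L$. So the chambers along a parallel line bound a Coxeter line. It is at finite Hausdorff distance from $L$, because only finitely many parallel lines lie in between.
\end{proof}

\begin{lemma}\label{lem:Eflats}
Let $x$ have type $\sE$. The neighbors $y$ of $x$ correspond bijectively to the Coxeter-plain flats and Coxeter flats $F_{xy}$ having Coxeter lines in the class $x$. They have type $\sT$ and type $\sE$ respectively.
\end{lemma}

\begin{proof}
Each such flat is periodic, and the class of its other family of lines is a neighbor of $x$. Conversely, let $y$ be a neighbor, and choose commuting non-trivial elements $g\in Z_x$ and $h\in Z_y$. Let $\ell$ be a wall in the class $x$. It is an axis of $g$.

As $g$ fixes no point, $y$ is not of type $\sD$. If $y$ is a tree, then $g$ preserves it and has an axis in it. By Lemma~\ref{lem:strip}, this axis is a wall in the class $x$, and we take the corresponding Coxeter-plain flat.

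Let $y$ have type $\sE$. The axes of $g$ and $h$ are not parallel, by Lemma~\ref{lem:strip}. So $g$ and $h$ act as independent translations on a Euclidean plane $\Pi\subset D$ \cite[II.7.20]{BH}. The union of the axes of $g$ is the product of a line and a tree. Hence some half-plane bounded by $\ell$ contains a half-plane of $\Pi$. By Lemma~\ref{lem:strip} and periodicity, $\Pi$ is tiled by a Euclidean triangle, and all lines transverse to $\ell$ have exponent $1$ in the direction of $\ell$. The same holds for a wall in the class $y$. So all exponents are $\pm1$, and parallel lines carry parallel arrows. The rank $0$ vertices of $\Pi$ therefore span a Coxeter flat, with Coxeter lines in both classes.
\end{proof}

\subsection{Relations between flats}
A set $W$ of neighbors of $x\in\I$ is \emph{even} if every $2$--cell lies in an even number of the flats $F_{xy}$ with $y\in W$. We call $x$ \emph{planar} if the set of all its neighbors is even and is the only non-empty even set. By Theorem~\ref{thm:HO} and Lemma~\ref{lem:cycles}, quasi-isometries preserve planarity.

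\begin{lemma}\label{lem:planar}
Vertices of types $\sD$ and $\sE$ are planar. A vertex of type $\sT$ is planar if and only if $\Gamma$ is a Euclidean triangle.
\end{lemma}

\begin{proof}
\emph{Type $\sD$.} A set of trees through $v$ is even exactly when it contains both ends or neither end of each edge of $\F_v$. This graph is connected.

\emph{Type $\sE$.} We claim that a $2$--cell $C$ of some $F_{xy}$ lies in exactly two of these flats. Let $u\in D$ be the vertex of the block of $C$, and $\ell$ the axis of $Z_x$ through $u$. If $\ell\subset Y$, then every $F_{xy}$ containing $C$ contains the unique Coxeter line through $C$ with wall $\ell$. Exactly two flats contain it as a Coxeter line.

If $\ell\not\subset Y$, then only Coxeter flats occur. A Coxeter flat through $C$ is determined by its Weyl chamber $\eta$, which must be one of the two having the positive direction of $\ell$ in their boundary. These two orient in the same way all edges except those dual to lines parallel to $\ell$. So the two resulting flats share the cells in the open strip between consecutive such lines that contains $u$. Thus both contain $C$, and both have Coxeter lines in the class $x$. This proves the claim.

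Hence the set of all neighbors is even. Moreover, an even set contains both or neither of the two flats through any Coxeter line in the class $x$. The walls of two such Coxeter lines are equal or bound a strip. Cut the strip along its parallel lines, using Lemma~\ref{lem:strip}. Each piece comes from a Coxeter flat. So the two Coxeter lines are joined by a chain in which consecutive terms lie in a common flat, and a non-empty even set contains all neighbors.

\emph{Type $\sT$.} If the tree $T$ has no neighbor of type $\sE$, then its flats lie in distinct blocks, and no non-empty set is even. Otherwise, after a translation, a Coxeter-plain flat of $T$ lies in $X_P\subset X$ for a Euclidean triangle $P$. Let $W$ consist of the neighbors of $T$ whose flats lie in $X_P$. A $2$--cell of one of these flats has two opposite edges on plain lines in the class $T$, joined by two directed paths. It lies in exactly one block flat of $T$. It also extends to exactly one Coxeter line in $X_P$ with wall in $T$. So $W$ is even.

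If $\Gamma\ne P$, then by (S1) each vertex of $P$ has a neighbor outside $P$. So $W$ omits a block flat, and $T$ is not planar. If $\Gamma=P$, then $W$ contains all neighbors. Any two consecutive rank $2$ vertices of $T$ lie on a common wall, so the flats of $T$ are connected through shared cells. Thus $T$ is planar.
\end{proof}

\subsection{The triangle $\Delta_{236}$}
For this graph all vertices are planar, and we need a separate argument.

\begin{lemma}\label{lem:G2}
If $\Gamma=\Delta_{236}$, then every automorphism of $\I$ preserves types.
\end{lemma}

\begin{proof}
Let $ab,bc,ac$ have labels $6,3,2$. There are six $A$--orbits of vertices: the orbits $\sT_a,\sT_b$ of $T_a,T_b$, where $T_c\in\sT_b$; the orbits $\sD_3,\sD_6$ of large vertices; and the classes $\sE_a,\sE_b$ of Coxeter lines with walls in $\sT_a,\sT_b$. Parallel lines of the tiling have the same type, while the two families of walls in a Coxeter flat have different types. By Lemma~\ref{lem:Eflats}, the adjacent pairs of orbits are
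\[
\sT_a\sT_b,\quad \sT_a\sD_6,\quad \sT_b\sD_6,\quad \sT_b\sD_3,\quad \sT_a\sE_a,\quad \sT_b\sE_b,\quad \sE_a\sE_b .
\]
Write $\approx$ for lying in the same $\Aut(\I)$--orbit.

We first show that $\sD_3\not\approx\sD_6$. Join two neighbors of a vertex $x$ if they are its neighbors in a $5$--cycle of $\I$, and call the resulting graph $H_x$. By the list above, a $5$--cycle through $v\in\sD_3$ has the form $\sD_3,\sT_b,\sT_a,\sD_6,\sT_b$, so it is a right triangle. By Section~\ref{ss:common}, $H_v$ is the Farey graph, which embeds in the plane.

Let $v\in\sD_6$. Basic triangles give $\F_v\subset H_v$. Take a Coxeter flat in which $v$ lies on a wall in a class $x\in\sE_b$, and let $T$ be the tree of this wall. The edge of the tiling leaving $v$ orthogonally lies in a tree $S$. It ends at a vertex labeled $2$ on the next parallel wall, whose tree we call $T^*$. Then $v,S,T^*,x,T$ is a $5$--cycle. The trees $T$ and $S$ are joined in $\F_v$ by a path of length three with exponents $1,1$ or $-1,-1$. So they are opposite vertices of a hexagon. By symmetry $H_v$ contains all three long diagonals of this hexagon, and thus a copy of $K_{3,3}$. Hence $\sD_3\not\approx\sD_6$.

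It follows that
\begin{itemize}
\item[$(*)$] every orbit $\approx\sT_b$ has a neighbor $\approx\sD_3$ and a neighbor $\approx\sD_6$.
\end{itemize}
All neighbors of an orbit $\approx\sD_3$ are $\approx\sT_b$. So $\sT_b\not\approx\sD_3$. We rule out the three remaining possibilities.

If $\sT_a\approx\sD_3$, then $\sD_6\approx\sE_a\approx\sT_b$. By $(*)$ for $\sE_a$ we get $\sE_b\approx\sD_6\approx\sT_b$. Then $(*)$ fails for $\sE_b$.

If $\sE_a\approx\sD_3$, then $\sT_a\approx\sE_b\approx\sT_b$. By $(*)$ for $\sE_b$ we get $\sD_6\approx\sT_b$. Then $(*)$ fails for $\sD_6$.

If $\sE_b\approx\sD_3$, then $\sE_a\approx\sT_b$, and $(*)$ for $\sE_a$ gives $\sT_a\approx\sD_6$. Since $\sD_6$ violates $(*)$, the set $\sT_a\cup\sD_6$ is an $\Aut(\I)$--orbit. The $5$--cycle
\[
T_c,\quad T_a,\quad v_{ab},\quad bT_a=bc\,T_a,\quad bc\,v_{ab}
\]
has one vertex in $\sT_b$ and four in this orbit. So some $5$--cycle has one vertex in $\sE_a$ and four in $\sT_a\cup\sD_6$. These four form a path of length three from $\sT_a$ to $\sT_a$ that alternates between $\sT_a$ and $\sD_6$, which is impossible.

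Thus $\sD_3$ is invariant. So are $\sT_b$ and $\sE_a$, the sets of vertices at distances $1$ and $3$ from it. Among the other vertices, $\sD_6$ consists of those with no neighbor in $\sE_a$, and $\sT_a$ of those with a neighbor in $\sD_6$.
\end{proof}

\begin{prop}\label{prop:types}
If $\Gamma$ is not exceptional, then the isomorphism $\I\to\I'$ induced by a quasi-isometry preserves types.
\end{prop}

\begin{proof}
By Lemma~\ref{lem:planar}, either both graphs are Euclidean triangles or neither is. If neither is, the vertices of type $\sT$ are the non-planar ones, and those of type $\sE$ are the planar vertices with a planar neighbor.

Otherwise $\Gamma=\Delta_{236}$. The intersection graph of $\Delta_{333}$ is the curve graph of the five-punctured sphere \cite{HO,HOV}, which is vertex-transitive. The same holds for $\Delta_{244}$, by commensurability and Theorem~\ref{thm:HO}. So Lemma~\ref{lem:G2} shows that $\Gamma'=\Delta_{236}$, and then that types are preserved.
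\end{proof}

\section{Classification and rigidity}\label{s:app}

We use two standard facts \cite[Lemma 2.2 and Corollary 2.4]{MSW}. Subgroups at finite Hausdorff distance are commensurable. The intersection of the $R$--neighborhoods of finitely many subgroups lies in a bounded neighborhood of their intersection.

\subsection{Quasi-isometries and Deligne complexes}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Theorem~\ref{thm:HO} and Proposition~\ref{prop:types}, $q$ induces an isomorphism $J\to J'$ taking trees to trees. Theorem~\ref{thm:J} gives an isomorphism $f\colon D\to D'$. Restricting to a chamber we get $\Gamma\cong\Gamma'$. Labels are preserved, since $L_v$ has girth $2m(v)$.

Let $g\in A$. Each block through $g$ contains a block flat through $g$. So by Lemma~\ref{lem:cycles}, $q(g)$ is uniformly close to every coset $f(gA_e)$. These are the cosets $f(g)A_{e'}$, with $e'$ ranging over the edges of $\Gamma'$. As the groups $A_{e'}$ have trivial intersection, $q(g)$ is uniformly close to $f(g)$.

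A finite index subgroup of $A_{e'}$ fixes only one point of $D'$. So distinct blocks are at infinite Hausdorff distance. Hence $q$ determines $f$ on rank $2$ vertices, and therefore everywhere.
\end{proof}

\subsection{Outer automorphisms}\label{ss:twist}
We first recall the usual twists. Suppose that $\Gamma$ is connected, has at least three vertices, has no valence one vertex on an edge labeled $2$, and violates (S1) or (S2). Then $\Gamma$ is separated by a subgraph $\Gamma_0$ that is either a large edge or spanned by some $\{a\}\cup a^\perp$. Indeed, suppose a vertex $a$, or an edge $ab$ labeled $2$, separates $\Gamma$. A complementary component contained in $a^\perp$ would be a vertex of valence one. So $\{a\}\cup a^\perp$ also separates.

This gives a proper amalgam $A=A_1*_{A_0}A_2$ of standard subgroups, with $A_0=A_{\Gamma_0}$. Let $z$ generate the center of $A_0$ if $\Gamma_0$ is a large edge, and let $z=a$ otherwise. The \emph{twist} $\psi$ is the identity on $A_1$ and is conjugation by $z$ on $A_2$. By considering fixed sets in $D$, we see that no non-trivial power of $z$ commutes with a non-trivial power of a generator outside $\Gamma_0$.

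\begin{proof}[Proof of Theorem~\ref{thm:class}]
Suppose $\Out(A)$ is finite. By the proof of \cite[Lemma 10.14]{HO}, $\Gamma$ is connected, has no vertex of valence one, and satisfies (S3). If $\Gamma$ is not stiff, we have a twist $\psi$ as above, and some $\psi^n$ with $n\ne0$ is conjugation by an element $w$. Then $w$ centralizes $A_1$ and $z^{-n}w$ centralizes $A_2$. Each $A_i$ fixes a unique vertex of the Bass--Serre tree. So $w\in A_1\cap A_2=A_0$, and $w$ is central in $A_0$.

The center of $A_0$ is $\langle z\rangle$, unless $z=a$ and $a^\perp=\{b\}$, in which case it is $\langle a,b\rangle$. An element $a^ib^j$ with $ij\ne0$ fixes only $v_{ab}$, so it commutes with no generator outside $\Gamma_0$. In either case the exponent of $z$ vanishes in both $w$ and $z^{-n}w$. This contradicts $n\ne0$.

Conversely, let $\Gamma$ be stiff. The exceptional cases are treated in \cite{CC}, so assume $\Gamma$ is not exceptional. Let $\theta\in\Aut(A)$, and let $f$ be given by Theorem~\ref{thm:main}. Uniqueness gives $f(gx)=\theta(g)f(x)$. So the automorphism
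\[
g\mapsto f(1)^{-1}\theta(g)f(1)=f(1)^{-1}f(g)
\]
permutes the subgroups $\langle a\rangle$, that is, it lies in $N_\Gamma$. If conjugation by $w$ lies in $N_\Gamma$, then it is an automorphism of $D$ at finite distance from left multiplication by $w$. Uniqueness gives $w=1$. This proves (1).

Part (2) follows from (1), Theorem~\ref{thm:main} and the commensurability of the exceptional groups.
\end{proof}

\subsection{Quasi-isometry groups}
The next lemma is a version of \cite[Proposition 40]{Cr}.

\begin{lemma}\label{lem:local}
Let $\Gamma$ be stiff, without right-angled vertices, and let $f$ be an automorphism of $D$ that permutes the standard trees. Then $f$ induces an element of $\Aut(X)$. If $\Gamma$ is star rigid, then $f(g)=f(1)\nu(g)$ for some $\nu\in N_\Gamma$ and all $g\in A$.
\end{lemma}

\begin{proof}
We claim that for every $g$ and every edge $e$, the map $h\mapsto f(g)^{-1}f(gh)$ on $A_e$ is an isomorphism onto some $A_{e'}$, taking generators to generators or their inverses.

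Let $e$ be large. The map induces an isomorphism $\F_{v_e}\to\F_{v_{e'}}$ taking base edge to base edge. An isomorphism of these graphs is determined by its restriction to one $m$--gon, so there are four possibilities. They are all realized by group isomorphisms, since we may exchange the two generators or invert both. After composing with one of these, our map is a deck transformation of $L_{v_e}$ fixing an edge, so it is the identity.

Every generator $a$ lies on a large edge, so $f$ is an isometry on each coset of $\langle a\rangle$. On a block labeled $2$, the map $f$ is a product of two such isometries. This proves the claim.

Hence $f$ induces an element of $\Aut(X)$, and $f(ga)=f(g)\nu_g(a)$ defines an element $\nu_g\in N_\Gamma$. By the claim, $\nu_g$ and $\nu_{ga}$ agree on $a$ and on all its neighbors. If $\Gamma$ is star rigid, then $\nu_g$ does not depend on $g$.
\end{proof}

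\begin{proof}[Proof of Theorem~\ref{thm:qi}]
Existence in (1) follows from Theorem~\ref{thm:main} and Lemma~\ref{lem:local}. An element of $\Aut(X)$ at finite distance from the identity preserves every flat, by Lemma~\ref{lem:cycles}. Each vertex is the intersection of the block flats through it, so such an element is trivial. Since the bound in Theorem~\ref{thm:main} is uniform, the quasi-action of a group quasi-isometric to $A$ is uniformly close to an action on $X$, which is proper and cocompact.

For (2), let $\rho\colon A'\to\Aut(X)$ be this action. It is faithful, because $A'$ is torsion-free \cite{CD}. A central element of $A'$ would have bounded displacement, so the center is trivial. Each $\theta\in\Aut(A')$ is a quasi-isometry, and so gives $f\in\Aut(X)$ with $f\rho(g)f^{-1}=\rho(\theta(g))$. After changing $\theta$ by an inner automorphism, $f$ moves a base vertex by a distance bounded independently of $\theta$. So the images of the generators under $\theta$ lie in a fixed finite set, and $\Out(A')$ is finite.

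A non-trivial Artin group with at most two generators has either infinite center or infinite outer automorphism group. So $\Gamma'$ has at least three vertices, and Theorem~\ref{thm:class} applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:strong}]
We first note that a star rigid graph is connected, since one can invert all generators of a component. It also has no right-angled vertex $u$. Indeed, inverting $u$ fixes the star of any other vertex not adjacent to $u$. If there is no such vertex, then $\Gamma$ is a star with all labels $2$, and we use a leaf in place of $u$.

Let $\Gamma$ be stiff, star rigid and not exceptional. By Theorem~\ref{thm:qi} and Lemma~\ref{lem:local}, every self quasi-isometry is close to a map $g\mapsto w\nu(g)$ with $\nu\in N_\Gamma$, and hence to an automorphism. Also $\Aut(X)=A\rtimes N_\Gamma$, which gives the last assertion of the theorem.

For the converse, an exceptional group is a non-normal finite index subgroup of a mapping class group whose finite index subgroups have trivial centralizers \cite{CC}. Conjugation by an element outside its normalizer is not close to an automorphism.

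In the other cases we adapt the construction in \cite[Section 11.2]{HO}. There is a proper amalgam $A=A_1*_{A_0}A_2$ of standard subgroups and an automorphism $\psi$ with the following properties: $\psi$ is the identity on $A_1$, it preserves $A_2$, and it fixes no non-trivial power of some generator. Indeed, if $\psi\in N_\Gamma$ is non-trivial and fixes the star of a vertex $a$, take $A_1$ generated by this star and $A_2=A_{\Gamma\setminus a}$. If $\Gamma$ is star rigid but not stiff, take the twist of Section~\ref{ss:twist}.

Let $H\subset A$ consist of the elements whose reduced form begins with a letter in $A_2\setminus A_0$. Define $q=\psi$ on $H$ and $q=\mathrm{id}$ elsewhere. An edge of the Cayley graph leaving $H$ ends in $A_0$, so $q$ is a bi-Lipschitz bijection. Suppose it is close to an automorphism $\theta$. Then $g^{-1}\theta(g)$ takes finitely many values on $A\setminus H$. So finitely many cosets of the fixed subgroup of $\theta$ cover $A\setminus H$. Two translates of $A\setminus H$ cover $A$, so this subgroup has finite index by Neumann's lemma \cite{Ne}. In the same way, using $H$, the maps $\theta$ and $\psi$ agree on a finite index subgroup. Thus $\psi$ fixes a finite index subgroup pointwise, a contradiction.
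\end{proof}

\subsection{Automorphisms of the intersection graph}

\begin{proof}[Proof of Theorem~\ref{thm:ivanov}]
By \cite[Proposition 5.1]{HOV}, automorphisms of $\I$ preserve types whenever $\Gamma\ne\Delta_{333}$ is a connected graph of large type that is not a tree. So by Theorem~\ref{thm:J} and Lemma~\ref{lem:local}, every automorphism of $\I$ agrees with a unique element of $\Aut(X)$ on the vertices of types $\sT$ and $\sD$.

We show that a vertex $x$ of type $\sE$ is determined by two of its neighbors of type $\sT$. Take consecutive walls $\ell\subset T$ and $\ell^*\subset T^*$ in the class $x$, in one Coxeter flat. By convexity, the strip between them realizes the distance $d$ from $T$ to $T^*$. The segments of length $d$ from $T$ to $T^*$ fill a product $C\times[0,d]$, where $C\subset T$ is a subtree containing $\ell$. If a vertex of type $\sE$ is adjacent to both $T$ and $T^*$, then $C$ contains one of its walls. So it suffices to show that $C$ does not branch along $\ell$.

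At a rank $2$ vertex, branching would give three directions in $T$ that are pairwise at distance $\pi$. This is impossible, as any two of them would differ by $\delta^{\pm1}$. From a rank $1$ vertex $gy_a$, the segment to $T^*$ crosses a tile $abc$ through $\{g\}$ to $gv_{bc}$. Each direction of $C$ at $gy_a$ gives a path of length $\pi$ in $\Gamma$ from $a$ to the midpoint of $bc$. All edges have length at least $2\pi/3$, so there are only two such paths.

Therefore $\Aut(X)\to\Aut(\I)$ is bijective. The pointwise stabilizer of a finite set in either space contains the pointwise stabilizer of a finite set in the other, so the map is a homeomorphism. The last assertion follows from Lemma~\ref{lem:local}.
\end{proof}

\section{Ending remarks and open questions}

Theorem~\ref{thm:ivanov} also has consequences for measure equivalence. Suppose that, in addition, $\Gamma$ contains no copy of $\Delta_{333}$. The theorem then verifies the hypothesis of the rigidity theorem of Horbez and Huang \cite{HH}. So every countable group measure equivalent to $A_\Gamma$ maps with finite kernel onto a lattice in $\Aut(X_\Gamma)$.

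Right-angled vertices cannot be allowed in Theorem~\ref{thm:qi}(2). Doubling $\Gamma$ along the star of such a vertex gives an Artin subgroup of index two.

Our argument uses both $\phi$ and $\phi^{-1}$. So it does not prove the further conjecture of \cite{HOV} that twistless graphs of large type are \emph{fundamental}, which concerns arbitrary embeddings of the subdivided graph in $\I_\Gamma$. Also, when the label $2$ is present we used the quasi-isometry to recognize types. By Theorem~\ref{thm:J}, a positive answer to the following question would settle \cite[Question 12.2]{HO} as well.

\begin{question}
Let $\Gamma,\Gamma'$ be stiff, with $\Gamma$ not exceptional. Does every graph isomorphism $\I_\Gamma\to\I_{\Gamma'}$ preserve types?
\end{question}

Finally, Proposition~\ref{prop:refine} does not use stiffness, which suggests the next step.

\begin{question}
Which two-dimensional Artin groups with infinite outer automorphism group are quasi-isometric to each other?
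\end{question}

\end{document}
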